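\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\ur}{\underline{\mathbf R}}

\begin{document}

\title[The gap between rank and border rank]{The sharp gap between rank and border rank at each order of approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest rank of a concise tensor in $\BC^m\ot\BC^m\ot\BC^m$ having a border rank $m$ decomposition of order $h$ is asymptotic to $(2h+1)m$. This holds for every fixed $h$, and more generally for $h=o(\log m)$. Thus the classical conversion of border rank into rank by interpolation is optimal, including its constant. Further results include the sharp constant $e+1$ for approximations of error degree $e$, and the sharp constant $(d-1)h+1$ for tensors with $d\geq 3$ factors. Landsberg and Micha{\l}ek had obtained a ratio of rank to border rank tending to $5/2$, and Zuiddam a ratio tending to $3$.
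\end{abstract}

\maketitle

\section{Introduction}

A tensor can be much cheaper to approximate than to write down exactly. The standard way to turn an approximation into an exact expression is polynomial interpolation, which multiplies the number of terms by a factor depending on the order of the approximation. This article shows that the full factor is needed, already for tensors of minimal border rank.

Let $A,B,C$ be finite dimensional complex vector spaces and let $T\in A\ot B\ot C$. The {\it rank} $\R(T)$ is the least number of tensors $a\ot b\ot c$ with sum $T$. The {\it border rank} $\ur(T)$ is the least $r$ such that $T$ lies in the closure of the tensors of rank at most $r$. An {\it approximation} of $T$ of {\it length} $r$, {\it order} $h$ and {\it error degree} $e$ is an identity
\begin{equation}\label{approx}
\sum_{p=1}^r a_p(\ep)\ot b_p(\ep)\ot c_p(\ep)=\ep^hT+\ep^{h+1}E_1+\cdots+\ep^{h+e}E_e ,
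\end{equation}
where the vectors depend polynomially on $\ep$ and the $E_j$ are tensors, possibly zero. Write $\R_h(T)$ for the least length of an approximation of order $h$, and $\R^e(T)$ for the least length of one of error degree $e$. The sequence $\R_h(T)$ is non-increasing, begins with $\R_0(T)=\R(T)$, and eventually equals $\ur(T)$, see \cite[Chapters 15 and 20]{BCS}.

Divide \eqref{approx} by $\ep^h$ and interpolate at $e+1$ nonzero values of $\ep$. This expresses $T$ as a sum of $(e+1)r$ rank one tensors. Truncating the vectors at degree $h$ gives $e\leq 2h$. Hence
\begin{equation}\label{interp}
\R(T)\leq (e+1)\,\R^e(T),\qquad \R(T)\leq (2h+1)\,\R_h(T).
\end{equation}
The definitions and the argument apply to tensors with $d$ factors, with $(d-1)h+1$ in place of $2h+1$.

A tensor is {\it concise} if each of the maps $A^*\to B\ot C$, $B^*\to A\ot C$, $C^*\to A\ot B$ that it defines is injective. A concise tensor in $\BC^m\ot\BC^m\ot\BC^m$ has border rank at least $m$, and is of {\it minimal border rank} if equality holds. Put
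$$
\rho_h(m)=\max\{\R(T)\mid T\in\BC^m\ot\BC^m\ot\BC^m \text{ is concise and }\R_h(T)=m\}.
$$
Each tensor in this set has minimal border rank, and each tensor of minimal border rank belongs to it for large $h$.

Our results are the following.
\begin{itemize}
\item The asymptotic value of $\rho_h(m)$ for $h=o(\log m)$. Theorem \ref{main} gives, for all $h,m\geq1$,
$$
\bigl(1-300\,m^{-1/(26h)}\bigr)(2h+1)m\ \leq\ \rho_h(m)\ \leq\ (2h+1)m .
$$
\item Optimality of the constant $e+1$ in \eqref{interp} for every $e$ (Theorem \ref{errthm}).
\item Optimality of the constant $(d-1)h+1$ for all $d\geq3$ and $h\geq 1$, again among tensors of minimal border rank (Theorem \ref{dthm}).
\end{itemize}
The examples contain algebraically independent parameters, so they are not explicit in the sense of complexity theory. We do not determine the growth of $\rho_h(m)$ when $h$ is much larger than $\log m$.

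\subsection{Background and previous work}
Rhodes conjectured that a tensor of border rank $m$ in $\BC^m\ot\BC^m\ot\BC^m$ has rank at most $2m-1$ \cite[Conjecture 0]{BB}. Landsberg and Micha{\l}ek disproved this and constructed tensors whose ratio of rank to border rank tends to $5/2$ \cite[\S6.5]{LM}. They asked whether the ratio is unbounded. Independently, Zuiddam \cite{Zui} used a bound of Bl\"aser \cite{Bla} to obtain explicit tensors of minimal border rank with ratio tending to $3$, and to $d$ when there are $d$ factors. For three factors we know of no larger ratio in the literature. The values $3$ and $d$ are those of the case $h=1$ of our theorems, and letting $h$ grow answers the question of \cite{LM}.

The bounds \eqref{interp} go back to Bini \cite{Bini}. See also \cite[Prop.~15.26]{BCS}, where the order is shifted by one, and \cite[\S2]{CJZ}, whose notation we follow. Lehmkuhl and Lickteig \cite{LL} gave an exponential upper bound for the order needed to attain the border rank. Ganesh, Koiran and Oliveira \cite{GKO} recently obtained much smaller orders and error degrees for certain classes of tensors, and deduced rank bounds by interpolation.

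Several ideas in the proofs are borrowed. Tensors of very different formats can share the terms of one approximation, as in Sch\"onhage's direct sum identity \cite{Sch} and its generalizations, see \cite{AL}. Our lower bound combines the elimination step of the substitution method (see \cite{AFT} and \cite[\S3]{LM}) with the transcendence degree argument of Motzkin and Belaga (see \cite[Chapter 5]{BCS}). The use of geometrically growing groups of parameters resembles the chronogram method of Fredman and Saks \cite{FS}. Jagie{\l}{\l}a and Jelisiejew \cite{JJ} showed that tensors of border rank at most $m$ are restrictions of concise tensors of minimal border rank $m$. Proposition \ref{concise} is a graded variant of their result that keeps track of the order.

\subsection{Organization}
In \S\ref{gradedsect} we give two tools for building approximations of a prescribed order. In \S\ref{countsect} we prove a lower bound for rank by counting parameters one level at a time. The tensors are constructed in \S\ref{mainsect}, where Theorems \ref{main} and \ref{errthm} are proved. Tensors with more factors are treated in \S\ref{dsect}.

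\subsection{Notation}
All vector spaces come with bases. A {\it position} in $V_1\ot\cdots\ot V_d$ is a $d$-tuple of basis vectors, one from each factor, and a tensor has an {\it entry} at each position. A {\it restriction} of $T$ is its image under a tensor product of linear maps. It has rank at most $\R(T)$. Elements of $\BC^n$ are multiplied coordinatewise, and $\langle x\rangle$ is the sum of the coordinates of $x$.

\section{Graded approximations}\label{gradedsect}

\subsection{Passing to a concise tensor}
Let $d\geq 3$, and give each basis vector of $V_1,\dots,V_d$ a {\it weight} in $\{0,\dots,h\}$. The weight of a position is the sum of the weights of its members. For $S\in V_1\ot\cdots\ot V_d$, let $S_{[j]}$ be the part of $S$ supported on the positions of weight $j$. Suppose $S_{[j]}=0$ for $j<h$. Multiplying each basis vector of weight $w$ by $\ep^w$ then turns a rank decomposition of $S$ into an approximation of $S_{[h]}$ of order $h$.

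\begin{proposition}\label{concise}
Let $S=S'+S''$ satisfy $S_{[j]}=0$ for $j<h$. Assume $S'=\sum_{p=1}^r v_{1,p}\ot\cdots\ot v_{d,p}$, where $r\geq1$ and every $v_{i,p}$ has a nonzero component of weight zero. Then for each $m\geq r+2^d\R(S'')$ there is a concise $\tilde T\in(\BC^m)^{\ot d}$ with $\R_h(\tilde T)=m$ and $\R(\tilde T)\geq\R(S_{[h]})$.
\end{proposition}

\begin{proof}
Every vector of $V_i$ is a sum of two vectors with nonzero components of weight zero. Expanding a rank decomposition of $S''$ in this way, we write $S=\sum_{p=1}^{m_0}v_{1,p}\ot\cdots\ot v_{d,p}$, where $m_0=r+2^d\R(S'')$ and all the vectors have such a component. It suffices to treat $m=m_0$, since one may afterwards take a direct sum with rank one tensors.

Consider $d$-tuples of filtrations $0=F^i_{-1}\subseteq F^i_0\subseteq\cdots\subseteq F^i_h\subseteq\BC^m$. Call such a tuple {\it admissible} if $\langle x_1\cdots x_d\rangle=0$ whenever $x_i\in F^i_{j_i}$ and $\sum j_i<h$. A coordinate function $\xi$ on $V_i$ gives a vector $x_\xi=(\xi(v_{i,p}))_p\in\BC^m$, and the entries of $S$ are the numbers $\langle x_{\xi_1}\cdots x_{\xi_d}\rangle$. So the spans of the $x_\xi$ with $\xi$ of weight at most $j$ form an admissible tuple. Enlarge it to a maximal admissible tuple. Then $F^i_h=\BC^m$, since no condition involves $F^i_h$.

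Choose splittings $F^i_j=F^i_{j-1}\op G^i_j$. Define a multilinear form $\tilde T$ on $(\BC^m)^d$ as follows: for $x_i\in G^i_{j_i}$, its value is $\langle x_1\cdots x_d\rangle$ if $\sum j_i=h$, and zero otherwise. The form $\langle x_1\cdots x_d\rangle$ has rank $m$ and no part of weight less than $h$, so $\R_h(\tilde T)\leq m$. Send each coordinate function $\xi$ of weight $j$ on $V_i$ to the $G^i_j$-component of $x_\xi$. By admissibility these maps pull $\tilde T$ back to $S_{[h]}$. Hence $\R(\tilde T)\geq\R(S_{[h]})$.

It remains to prove concision, which also gives $\R_h(\tilde T)\geq m$. The kernel of $\tilde T$ in the $i$-th factor is graded. Let $x\in G^i_j$ lie in it. Then $\langle x\prod_{l\neq i}x_l\rangle=0$ whenever $x_l\in F^l_{j_l}$ and $\sum_{l\ne i} j_l\leq h-j$. If $j\geq1$, adding $x$ to $F^i_{j-1}$ preserves admissibility. By maximality $x\in F^i_{j-1}$, so $x=0$. If $j=0$, fix $p$. In one of the other factors take the $p$-th standard basis vector, which lies in $F^l_h$. In each remaining factor take an element of $F^l_0$ with nonzero $p$-th coordinate. This shows that the $p$-th coordinate of $x$ vanishes.
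\end{proof}

\subsection{Prescribing a sparse set of entries}

\begin{lemma}\label{completion}
Totally order the union of the bases of $B$ and $C$, and let $\mathcal D$ be a set of positions in $A\ot B\ot C$. Assign $(a,b,c)\in\mathcal D$ to the later of $b$ and $c$. If at most $n$ positions are assigned to each basis vector, then any prescribed entries on $\mathcal D$ are attained by a tensor of rank at most $2n$.
\end{lemma}

\begin{proof}
Choose general vectors $x_a,y_b,z_c\in\BC^n$, indexed by the three bases. Any $n$ or fewer of the products $x_az_c$ are linearly independent, being the values of distinct monomials at $n$ general points. The same holds for the $x_ay_b$. For any $y'_b,z'_c\in\BC^n$, the tensor with entries
$$
\langle x_ay'_bz_c\rangle+\langle x_ay_bz'_c\rangle
$$
has rank at most $2n$. We choose the primed vectors in the given order. The positions assigned to $b$ involve only vectors $z'_c$ that have already been chosen. They impose at most $n$ linear equations on $y'_b$, with independent coefficient vectors $x_az_c$, and so can be satisfied. The argument for $z'_c$ is the same.
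\end{proof}

\section{Bounding rank by counting parameters level by level}\label{countsect}

The following lemma says that when part of a tensor already has large rank, each further coordinate of a decomposition has little freedom.

\begin{lemma}\label{step}
Let $T=\sum_{i=1}^Nv_i\ot w_i$, where $v_i\in V_1$ and $w_i\in V_2\ot\cdots\ot V_d$ has rank one. Let $Z$ be a set of positions in $V_2\ot\cdots\ot V_d$. Suppose that every tensor agreeing with $T$ at all positions $(v,z)$ with $z\in Z$ has rank at least $N'$. Let $\xi$ be a coordinate function on $V_1$. Let $F\subset\BC$ be a field containing the entries $w_i(z)$ and $T(\xi,z)$ for all $i$ and all $z\in Z$. Then $F(\xi(v_1),\dots,\xi(v_N))$ has transcendence degree at most $N-N'$ over $F$.
\end{lemma}

\begin{proof}
Choose $I$ such that the $w_i|_Z$ with $i\in I$ form a basis of the span of all the $w_i|_Z$. Expressing the others in this basis gives a tensor $\sum_{i\in I}v_i'\ot w_i$ that agrees with $T$ at all $(v,z)$ with $z\in Z$. Thus $|I|\geq N'$. The numbers $\xi(v_i)$ solve the linear system
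$$
\sum_{i=1}^N\xi(v_i)\,w_i(z)=T(\xi,z),\qquad z\in Z,
$$
which is defined over $F$ and has rank $|I|$. So $|I|$ of them are affine linear functions, over $F$, of the rest.
\end{proof}

Now give each basis vector of $A,B,C$ a {\it level} in $\{0,\dots,L-1\}$. Levels need not be related to weights. Let $n_s$ be the total number of basis vectors of level $s$. For $T\in A\ot B\ot C$, let $T_s$ be its restriction to the basis vectors of level at most $s$. Call an entry {\it simple} if one member of its position has strictly larger level than the other two.

\begin{proposition}\label{count}
Let $0<\delta<1$ and $r,K_0,\dots,K_{L-1}>0$. Assume $n_s\leq(1+\delta)K_s$ for all $s$, and $K_{s-1}\leq\delta K_s$ for $s\geq 1$. Suppose that, for each $s$, the entries of $T_s$ have transcendence degree at least $rK_s$ over the field generated by the simple entries of $T_s$. Then $\R(T)\geq(1-3\delta)Lr$.
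\end{proposition}

\begin{proof}
Put $N_s=\R(T_s)$, $N_{-1}=0$ and $\Delta_s=N_s-N_{s-1}\geq0$. Fix $s$ and a decomposition of $T_s$ with $N_s$ terms. Start with the field generated by the simple entries of $T_s$, and adjoin the coordinates of the vectors of this decomposition in order of increasing level. Each basis vector accounts for $N_s$ numbers.

For a basis vector of level $j$, these numbers raise the transcendence degree by at most $N_s-N_{j-1}$. This is clear for $j=0$. For $j\geq1$, apply Lemma \ref{step}, where $Z$ consists of the pairs of basis vectors of level less than $j$ in the other two factors. The $w_i(z)$ have already been adjoined, and the entries $T_s(\xi,z)$ are simple. A tensor agreeing with $T_s$ over $Z$ restricts to $T_{j-1}$, so we may take $N'=N_{j-1}$.

The final field contains all entries of $T_s$. Therefore $rK_s\leq\sum_{j\leq s}n_j(N_s-N_{j-1})$, which gives
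$$
r\leq(1+\delta)\sum_{j=0}^s\delta^{s-j}\sum_{i=j}^s\Delta_i\leq\frac{1+\delta}{1-\delta}\sum_{i=0}^s\delta^{s-i}\Delta_i .
$$
Summing over $s$ yields $Lr\leq(1+\delta)(1-\delta)^{-2}\R(T)$. Finally, $(1-\delta)^2/(1+\delta)\geq1-3\delta$.
\end{proof}

\section{Tensors of minimal border rank for which interpolation is optimal}\label{mainsect}

We place $L$ tensors of different formats in one sum of $r$ rank one terms. Each of them contributes nearly $r$ to the rank, through its own group of parameters. These groups lie alternately in $B$ and in $C$, which lets us add two of them for each unit of order.

\subsection{The construction}\label{construction}
Fix integers $L\geq1$ and $D\geq2$, and put $Q=D^2$. For $0\leq s<L$ let $t_s=Q^{2(L-s)}$. Let $r\geq2t_0^2$ be a multiple of $t_0$, and put
$$
k_s=r/t_s,\qquad K_s=Qk_s,\qquad \mu_s=\lceil s/2\rceil,\qquad \nu_s=\lfloor s/D\rfloor,\qquad h_0=\mu_{L-1}+\nu_{L-1}.
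$$
For each {\it index} $s$ take three spaces, with the following dimensions and weights:
$$
\begin{array}{c|ccc}
 & A_s & H_s & P_s\\ \hline
\text{dimension} & t_s & K_s & k_s\\
\text{weight} & h_0-\mu_s-\nu_s & \mu_s & \nu_s
\end{array}
$$
All weights lie in $\{0,\dots,h_0\}$. A reader interested only in a fixed order may take $D\geq L$, so that all the $\nu_s$ vanish. Set
$$
A=A_0\op A_1\op A_2\op\cdots,\quad B=H_0\op P_1\op H_2\op\cdots,\quad C=P_0\op H_1\op P_2\op\cdots .
$$
Number the basis of each summand starting from zero. Define
$$
S'=\sum_{p=0}^{r-1}a_p\ot b_p\ot c_p
$$
by giving the components of $a_p,b_p,c_p$. The component in $A_s$ is the basis vector numbered $p\bmod t_s$. The component in $P_s$ is the basis vector numbered $\lfloor p/t_s\rfloor$. The $rK_s$ coordinates of the components in $H_s$ are the {\it parameters of index $s$}. The parameters of all indices are chosen algebraically independent over $\BQ$. Since $A_{L-1}$, $H_0$ and $P_0$ have weight zero, each of $a_p,b_p,c_p$ has a nonzero component of weight zero.

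A {\it block} is a space $A_u\ot X\ot Y$, where $X$ and $Y$ are summands of $B$ and $C$. We allow the last two factors to be written in either order. The block is {\it pure} if neither $X$ nor $Y$ is one of the $H_s$. A block that is not pure is {\it early} if $X$ or $Y$ has index less than $u$, and {\it late} otherwise.

\begin{lemma}\label{weights}
Late blocks have weight at least $h_0$. Those of weight $h_0$ are exactly the blocks $A_u\ot H_x\ot P_y$ with $x,y\geq u$, $\mu_x=\mu_u$ and $\nu_y=\nu_u$. They satisfy $x\leq y$.
\end{lemma}

\begin{proof}
In a late block $A_u\ot H_x\ot H_y$ we have $x\neq y$, so we may assume $y\geq u+1$. Then $\mu_y>u/2\geq\nu_u$ and $\mu_x\geq\mu_u$, so the weight exceeds $h_0$.

A late block $A_u\ot H_x\ot P_y$ has weight $h_0+(\mu_x-\mu_u)+(\nu_y-\nu_u)$, and both differences are nonnegative. As $H_x$ and $P_y$ lie in different factors, $x\equiv y\pmod 2$. So $x>y$ would give $x\geq u+2$ and $\mu_x>\mu_u$.
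\end{proof}

Let $\Pi$ be the projection onto the late blocks of weight $h_0$. For fixed $u$, those with $H_x\subset B$ add up to a space of the form $A_u\ot B'\ot C'$, and so do those with $H_x\subset C$. Hence, for every tensor $U$,
\begin{equation}\label{pirank}
\R(\Pi U)\leq 2L\,\R(U).
\end{equation}

\begin{lemma}\label{lower}
$\R(\Pi S')\geq(1-6/Q)Lr$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{count} to $T=\Pi S'$ with $\delta=2/Q$. Give $H_s$ and $P_s$ level $s$, and give all of $A$ level zero. Since $\dim A\leq2t_0\leq k_0$, we have $n_s\leq K_s+2k_s=(1+\delta)K_s$. Also $K_{s-1}=K_s/Q^2$.

The entries of $S'$ in a block $A_u\ot H_x\ot P_y$ are sums of parameters of index $x$. If this block contains a nonzero simple entry of $T_s$, then $x<y\leq s$ by Lemma \ref{weights}. So the simple entries of $T_s$ lie in the field generated by the parameters of index less than $s$.

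On the other hand, $T_s$ agrees with $S'$ on the block $A_s\ot H_s\ot P_s$. The map $p\mapsto(p\bmod t_s,\lfloor p/t_s\rfloor)$ is a bijection onto the pairs of basis vectors of $A_s$ and $P_s$. So the entries in this block are exactly the $rK_s$ parameters of index $s$.
\end{proof}

\subsection{Cancelling the terms of low weight}

\begin{proposition}\label{cancel}
There is a tensor $S''$ of rank at most $17r/D$ such that $S=S'+S''$ satisfies $S_{[j]}=0$ for $j<h_0$ and
$$
\R(S_{[h_0]})\geq(1-19/D)Lr .
$$
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the set of positions in early blocks of weight at most $h_0$. Order the basis vectors of $B$ and $C$ by index, breaking ties arbitrarily. Fix a basis vector in a summand $Y$ of index $y$. We count the positions assigned to it as in Lemma \ref{completion}.

Such a position lies in a block $A_u\ot X\ot Y$, where $X$ has index $x\leq y$ and $i=u-x\geq1$. The weights of $X$ and $Y$ add up to at most $\mu_u+\nu_u$. If $X=H_x$, then $\nu_y-\nu_u\leq\mu_u-\mu_x\leq i$, because $Y$ has weight at least $\nu_y$. If $X=P_x$, then $Y=H_y$ and $\mu_y-\mu_u\leq\nu_u-\nu_x\leq i$. In both cases $y-u<D(i+1)$, so
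$$
0\leq y-x<D(i+1)+i\leq3Di .
$$
For each $i$ there are thus at most $3Di$ choices of $x$. Each choice determines the block and contributes at most $t_uK_x=rQ^{1-2i}$ positions. Since $Q\geq 4$, the total is at most
$$
3Dr\sum_{i\geq1}iQ^{1-2i}=\frac{3Dr}{Q(1-Q^{-2})^2}\leq\frac{4r}{D}.
$$
By Lemma \ref{completion}, some tensor $U$ of rank at most $8r/D$ agrees with $S'$ on $\mathcal D$.

Let $\pi$ be the projection onto the pure blocks. It is a tensor product of projections, so $\R(\pi U)\leq\R(U)$. Since $Q^2$ divides every $t_s$, the components of $b_p$ and $c_p$ in the spaces $P_s$ depend only on $\lfloor p/Q^2\rfloor$. Collecting terms gives $\R(\pi S')\leq r/Q^2$. Put
$$
S''=-\pi S'-U+\pi U,\qquad\text{so that}\qquad S=(1-\pi)(S'-U).
$$
Then $\R(S'')\leq17r/D$. The tensor $S$ vanishes on the pure blocks and on $\mathcal D$. By Lemma \ref{weights}, $S_{[j]}=0$ for $j<h_0$ and $S_{[h_0]}=\Pi S'-\Pi U$. Lemma \ref{lower} and \eqref{pirank} now give
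$$
\R(S_{[h_0]})\geq(1-6/D^2-16/D)Lr\geq(1-19/D)Lr. \qedhere
$$
\end{proof}

\subsection{The sharp constants}

\begin{theorem}\label{main}
For all integers $h,m\geq1$,
$$
\bigl(1-300\,m^{-1/(26h)}\bigr)(2h+1)m\ \leq\ \rho_h(m)\ \leq\ (2h+1)m .
$$
In particular, $\rho_h(m)\sim(2h+1)m$ as $m\to\infty$ whenever $h=o(\log m)$.
\end{theorem}

\begin{proof}
The upper bound is \eqref{interp}. For the lower bound we may assume $m^{1/(26h)}>300$. Put
$$
D=\lfloor m^{1/(26h)}\rfloor\geq300,\qquad \ell=h-\lfloor 2h/D\rfloor,\qquad L=2\ell+1 .
$$
Then $h_0=\ell+\lfloor2\ell/D\rfloor\leq h$ and $(1-2/D)(2h+1)\leq L\leq3h$. Moreover $t_0^2=D^{8L}\leq D^{24h}\leq m/D^2$.

Let $r$ be the largest multiple of $t_0$ not exceeding $(1-136/D)m$. Then $r\geq(1-137/D)m\geq m/2\geq2t_0^2$, so \S\ref{construction} applies. Take $S=S'+S''$ from Proposition \ref{cancel}. We have $r+8\R(S'')\leq(1+136/D)r\leq m$. Proposition \ref{concise} gives a concise $\tilde T\in\BC^m\ot\BC^m\ot\BC^m$ with $\R_{h_0}(\tilde T)=m$, hence $\R_h(\tilde T)=m$, and
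$$
\R(\tilde T)\geq(1-19/D)Lr\geq(1-158/D)(2h+1)m .
$$
Finally, $158/D\leq300\,m^{-1/(26h)}$.
\end{proof}

\begin{theorem}\label{errthm}
For every $e\geq1$, the supremum of $\R(T)/\R^e(T)$ over all nonzero tensors with three factors equals $e+1$.
\end{theorem}

\begin{proof}
The upper bound is \eqref{interp}. Apply Proposition \ref{cancel} with $L=e+1$ and $D\geq L$, so that all $\nu_s=0$. The largest weight in $A$ is $h_0$. The largest weights in $B$ and $C$ add up to $\mu_{L-1}+\mu_{L-2}=e$. So $S$ is supported in weights $h_0,\dots,h_0+e$, and
$$
\R^e(S_{[h_0]})\leq\R(S)\leq(1+17/D)r,\qquad \R(S_{[h_0]})\geq(1-19/D)(e+1)r .
$$
Let $D\to\infty$.
\end{proof}

\begin{remark}
Fix $j<h$. By \eqref{interp}, the tensors of Theorem \ref{main} satisfy $\R_j(\tilde T)\geq\bigl(\frac{2h+1}{2j+1}-o(1)\bigr)\R_h(\tilde T)$. Thus every step of the sequence $\R_0\geq\R_1\geq\cdots$ can be a drop by a constant factor.
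\end{remark}

Large ranks also occur among the abelian tensors of \cite{LM}. Let $Red(n)$ be the closure, in the Grassmannian of $n$-planes in $\operatorname{End}(\BC^n)$, of the set of simultaneously diagonalizable $n$-planes. Each of its points contains the identity, and is the space of slices of a concise tensor of border rank $n$.

\begin{corollary}\label{abelian}
For all $h,m\geq1$, some point of $Red(2m)$ defines a tensor of rank at least $\rho_h(m)$.
\end{corollary}

\begin{proof}
Let $T$ attain $\rho_h(m)$, and regard $T(A^*)\subset\operatorname{Hom}(C^*,B)$ as a subspace of $\operatorname{End}(B\op C^*)$. The tensor $T$ is a limit of concise tensors of rank $m$. For each of these, the corresponding subspace lies in a copy of the algebra $(\BC[x]/(x^2))^m$ acting on itself. This algebra belongs to $Red(2m)$, being the limit of $(\BC[x]/(x^2-\ep))^m$. By compactness, $T(A^*)$ lies in some $E\in Red(2m)$. The tensor defined by $E$ restricts to $T$.
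\end{proof}

Theorem \ref{main} determines $\rho_h(m)$ within a factor of two as long as $h\leq\log m/(26\log600)$. We have no better lower bound for larger $h$.

\begin{question}
Does $\max_h\rho_h(m)$ grow faster than $m\log m$? Is it $o(m^2)$?
\end{question}

\section{Tensors with more than three factors}\label{dsect}

Let $\rho_{d,h}(m)$ be the largest rank of a concise $T\in(\BC^m)^{\ot d}$ with $\R_h(T)=m$.

\begin{theorem}\label{dthm}
For fixed $d\geq3$ and $h\geq1$,
$$
\lim_{m\to\infty}\frac{\rho_{d,h}(m)}{m}=(d-1)h+1 .
$$
\end{theorem}

\begin{proof}
Interpolation gives the upper bound. For the lower bound we distribute the parameters cyclically over $d-1$ of the factors.

{\it The tensor.} Put $L=(d-1)h+1$ and fix an integer $Q\geq2$. Define $\lambda_{L-1}=1$ and $\lambda_{s-1}=(Q\lambda_s)^{d-1}$. For $0\leq s<L$ let $t_s=Q\lambda_s^{d-2}$. Let $k\geq\lambda_0t_0$ be a multiple of $\lambda_0$, and put
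$$
k_s=k/\lambda_s,\qquad K_s=Qk_s,\qquad \mu_s=\lceil s/(d-1)\rceil,\qquad r=Qk^{d-2}=t_sk_s^{d-2}.
$$
The factors are $A=\bigoplus_sA_s$ and $B^f=\bigoplus_sB^f_s$ for $1\leq f\leq d-1$. The space $A_s$ has dimension $t_s$ and weight $h-\mu_s$. If $f\equiv s\pmod{d-1}$, we write $H_s=B^f_s$ and give it dimension $K_s$ and weight $\mu_s$. The other $d-2$ spaces $B^f_s$ have dimension $k_s$ and weight zero.

Let $S'$ be a sum of rank one tensors indexed by $0\leq p<r$, whose vectors have the following components. In $A_s$ take the basis vector numbered $p\bmod t_s$. In the spaces $B^f_s\neq H_s$ take the basis vectors numbered by the $d-2$ digits of $\lfloor p/t_s\rfloor$ in base $k_s$. The coordinates in the spaces $H_s$ are algebraically independent parameters. All these vectors have nonzero components of weight zero, in $A_{L-1}$ and in the $B^f_0$.

{\it Cancellation.} Consider the part of $S'$ in a block $A_u\ot B^1_{x_1}\ot\cdots\ot B^{d-1}_{x_{d-1}}$. If no factor of the block is one of the $H_s$, this part has rank at most $r/Q$, because its vectors in the last $d-1$ factors depend only on $\lfloor p/Q\rfloor$. If some $x_f=x$ is less than $u$, bound the rank by the product of all the dimensions except that of one $B^g_{x_g}$ with $g\neq f$. This product is at most
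$$
t_uK_x(Qk)^{d-3}=r\,\frac{(Q\lambda_u)^{d-2}}{\lambda_x}\leq\frac rQ .
$$
Let $S=S'+S''$ be obtained by deleting the parts of both kinds, so that $\R(S'')\leq L^dr/Q$. Every remaining block has a factor $H_x$ with $x\geq u$, and so has weight at least $h$. Put $T=S_{[h]}$.

{\it The rank of $T$.} Let $\Omega_s$ be the set of positions in the blocks $A_u\ot X^1\ot\cdots\ot X^{d-1}$ in which $u\leq s$ and each $X^f$ is either $B^f_u$ or some $H_x\subset B^f$ with $u<x\leq s$. Put $\Omega_{-1}=\emptyset$. Call the block {\it diagonal} if $X^f=B^f_u$ for all $f$.

A diagonal block has weight $h$. There $T$ agrees with $S'$, and its entries are the $rK_u$ parameters in $H_u$. If $H_x\subset B^f$ and $x>u$, then $H_x$ has larger weight than $B^f_u$: indeed $\mu_x\geq1$, and if $B^f_u=H_u$ then $x\geq u+d-1$. So the other blocks in $\Omega_s$ have weight greater than $h$, and $T$ vanishes on them.

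Let $N_s$ be the least rank of a tensor agreeing with $T$ on $\Omega_s$, so that $N_{-1}=0$. Taking the sum of the diagonal blocks shows that $N_s\leq Lr$. Fix such a tensor $T'$ and a decomposition of it with $N_s$ terms. Let $F$ be the field generated by the coordinates of this decomposition in all summands of index at most $s$ other than $H_s$. There are at most $dL$ such summands, each of dimension at most $k_s$. So $F$ has transcendence degree at most $dLk_sN_s\leq dL^2k_sr$ over $\BQ$.

Let $Z$ be obtained from $\Omega_{s-1}$ by forgetting the factor that contains $H_s$. Any tensor agreeing with $T'$ over $Z$ agrees with $T$ on $\Omega_{s-1}$, and so has rank at least $N_{s-1}$. A basis vector of $H_s$ together with an element of $Z$ forms a position in a non-diagonal block of $\Omega_s$, where $T'$ is zero. By Lemma \ref{step}, each of the $K_s$ coordinate functions on $H_s$ adds at most $N_s-N_{s-1}$ to the transcendence degree of $F$. The resulting field contains the entries of the diagonal block of index $s$. Hence
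$$
rK_s\leq dL^2k_sr+K_s(N_s-N_{s-1}),
$$
that is, $N_s-N_{s-1}\geq(1-dL^2/Q)r$. Summing over $s$ gives $\R(T)\geq N_{L-1}\geq(1-dL^2/Q)Lr$.

{\it Conclusion.} By Proposition \ref{concise}, $\rho_{d,h}(m)\geq\R(T)$ whenever $m\geq(1+2^dL^d/Q)r$. For large $m$, take the largest $k$ allowed by this inequality. The ratio of consecutive possible values of $r$ tends to one, so
$$
\liminf_{m\to\infty}\frac{\rho_{d,h}(m)}m\geq L\,\frac{1-dL^2/Q}{1+2^dL^d/Q}.
$$
Let $Q\to\infty$.
\end{proof}

\end{document}
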